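\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ad}{\operatorname{ad}}

\title{Algebraic foliations with prescribed holonomy\\ and transcendence of unfoldings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The singular points of a holomorphic foliation on an invariant rational curve can be moved freely without changing the holonomy. We prove that this is impossible among algebraic foliations. If the Camacho--Sad indices are generic and the holonomy group is not solvable, only countably many configurations of singular points occur among all the foliations of all projective surfaces with that holonomy. In particular, algebraizability of a germ is not a property of its holonomy, and the very general member of Mattei's universal unfolding of a generic polynomial germ of multiplicity at least three is not algebraizable. This follows from an Ax--Schanuel theorem for the Taylor coefficients of an isoholonomic deformation. The main step is to compute the Zariski closure of the orbit of a holonomy representation under the braids of an arbitrary algebraic family of configurations. As a second application, one member with generic indices and non-solvable holonomy forces the very general member of a non-isotrivial algebraic family to have a free holonomy group.
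\end{abstract}

\tableofcontents

\section{Introduction and main statements}

This paper compares two properties of a germ of holomorphic foliation of $(\C^2,0)$. The first is to have a given \textbf{holonomy}. The second is to be \textbf{algebraizable}, that is, analytically equivalent to a singularity of a foliation on a smooth projective surface. Thom asked whether the holonomy and the separatrices determine a germ. Mattei \cite{M} measured what the holonomy leaves undetermined: every germ has a universal equisingular unfolding, with a finite dimensional base, along which the holonomy is constant. His construction is by gluing and gives no equations.

Calsamiglia and Genzmer \cite{CG} obtained equations for unfoldings of homogeneous dicritical germs. Their unfoldings are pull-backs by rational maps, and are polynomial when the initial form is. A second source of explicit deformations with constant holonomy is the Riccati equation. There each member is an algebraic foliation, although the coefficients depend transcendentally on the parameter, through the sixth Painlev\'e equation and the Garnier systems. Genzmer \cite{Ge} has put both situations in a common framework. It is natural to ask whether other polynomial germs can be unfolded through algebraic foliations. This would give nonlinear analogues of the Painlev\'e equations.

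Algebraizability has been studied separately. There are positive results in the presence of a meromorphic first integral \cite{Ca,CaS,GM}. Non-algebraizable germs were found by Genzmer and Teyssier \cite{GT}, Calsamiglia and Sad \cite{CaS}, and Ram\'irez \cite{Ra}, in each case by using the infinitely many parameters of the holonomy. This leaves open whether a germ with the holonomy of a polynomial germ must be algebraizable.

We answer both questions in the negative for generic indices. The mechanism is a rigidity property of algebraic foliations: their holonomy determines the position of their singular points, up to countably many choices.

\subsection{Algebraic foliations with given holonomy}

Fix $n\geq4$. A \emph{pair} $(\F,E)$ consists of a holomorphic foliation on a smooth surface and a smooth compact invariant rational curve $E$, which contains exactly $n$ singular points $p_1,\dots,p_n$. We require that the eigenvalue tangent to $E$ be non-zero at each $p_i$. The quotient $\alpha_i$ of the other eigenvalue by this one is the Camacho--Sad index, and $\sum\alpha_i=E\cdot E$ by \cite{CS}. We say that the indices are \textbf{generic} if
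\[
\alpha_1,\dots,\alpha_{n-1}\text{ satisfy no non-trivial polynomial equation of degree}\leq2\text{ over }\Q.
\]
Let $x$ be the coordinate on $E$ in which $p_1=0$, $p_2=1$ and $p_n=\infty$. The \emph{configuration} $p=(p_i)$ is a point of the moduli space $\M=M_{0,n}$, of dimension $n-3$. We denote its universal cover, the Teichm\"uller space, by $\T$.

The holonomy is a representation of the fundamental group of $E\setminus\{p_i\}$ in $\mathrm{Diff}(\C,0)$. Two pairs are \emph{isoholonomic} if they have the same indices and some orientation preserving homeomorphism $E\to E'$, sending $p_i$ to $p_i'$, makes their holonomy representations formally conjugate. A pair is \emph{algebraic} if its surface is projective.

\begin{thm}[Rigidity of algebraic foliations]\label{t:rigid}
Let $(\F,E)$ be a pair with generic indices. Let $\mathcal A\subset\M$ be the set of configurations of the algebraic pairs isoholonomic to it.
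\begin{enumerate}
\item If the holonomy group is not solvable, then $\mathcal A$ is at most countable.
\item If the holonomy group is solvable and $E\cdot E\leq0$, then $\mathcal A=\M$.
\end{enumerate}
\end{thm}

There is no restriction on the surfaces or on the degrees, and nothing is assumed away from $E$. The theorem applies to the line at infinity of a polynomial vector field. It also applies to any component with generic indices in the reduction of a singularity, dicritical or not.

The closest earlier result is the factorization theorem of Claudon, Loray, Pereira and Touzet \cite{CLPT} for representations of quasi-projective groups in the group of formal diffeomorphisms. It restricts the unfoldings that are themselves algebraic. It does not apply to a deformation of Painlev\'e type, in which only the members are algebraic.

Call a germ \emph{generic of multiplicity $n-1$} if one blow-up turns it into a pair with generic indices. Its configuration is then its tangent cone. For $n=4$ and generic $\alpha_i$, an example is the polynomial germ in the variables $(u,v)$ given, with $x=v/u$ and $y=u$, by
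\begin{equation}\label{e:example}
\frac{\dd y}{y}=\left(\frac{\alpha_1}{x}+\frac{\alpha_2}{x-1}+\frac{\alpha_3}{x+1}+\frac{y+y^2}{x(x-1)}\right)\dd x .
\end{equation}
Its holonomy is not solvable (Corollary \ref{c:solvable}).

\begin{cor}\label{c:germs}
Let $\F$ be a generic germ of multiplicity at least three with non-solvable holonomy.
\begin{enumerate}
\item For each $t\in\T$ there is a germ $\F_t$ with tangent cone $p(t)$, isoholonomic to $\F$ and conjugate to it by a transversely holomorphic homeomorphism. At most countably many $\F_t$ are algebraizable.
\item In any equisingular unfolding of $\F$ along which the configuration varies, the algebraizable members lie in a countable union of proper analytic subsets of the base.
\end{enumerate}
\end{cor}

The cross-ratios of the tangent cone are among Mattei's moduli \cite{M,CG}, so item 2 applies to the universal unfolding. Thus formulas like those of \cite{CG} cannot exist for the universal unfolding of \eqref{e:example}, even with coefficients that are transcendental in the parameter. In multiplicity three the cross-ratio is the only modulus, and Thom's question for algebraic germs has the following answer.

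\begin{cor}\label{c:three}
Let $\F$ be a generic germ of multiplicity three, with non-real indices and non-solvable holonomy. The germs isoholonomic to $\F$ form a continuum of analytic classes, of which at most countably many are algebraizable.
\end{cor}

In higher multiplicity there are further moduli, which do not move the tangent cone. Our method says nothing about them. We also do not treat non-generic indices.

\subsection{Transcendence of isoholonomic deformations}

From now on generic indices are fixed. Put
\[
V=\Big\{v\in\C^{n-1}:\sum_{i<n}\alpha_iv_i=0\Big\},\qquad\dim V=n-2.
\]
For $p\in\M$ and a sequence $w=(w_k)_{k\geq1}$ of vectors $w_k=(w_{i,k})_i\in V$, consider the formal equation
\begin{equation}\label{e:nf}
\frac{\dd y}{y}=\sum_{i<n}\alpha_i\Big(1+\sum_{k\geq1}w_{i,k}\,y^k\Big)\frac{\dd x}{x-p_i}.
\end{equation}
A linear change of $y$ acts by a \emph{scaling} $w_k\mapsto c^kw_k$.

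\begin{prop}[Normal forms]\label{p:nf}
The holonomy of a pair with configuration $p$ is formally conjugate to that of an equation \eqref{e:nf}, which is unique up to scaling. If the pair is algebraic, the numbers $p_i$ and $w_{i,k}$ lie in a finitely generated extension of $\Q$.
\end{prop}

Normal forms of this kind are known; see Ortiz, Rosales and Voronin \cite{ORV}, and Costin \cite{Co}. The idea of detecting non-algebraizability through the field generated by a normal form is due to Ram\'irez \cite{Ra}.

Call a set of positive integers \emph{stable} if it contains the sum of any two \emph{distinct} elements. Let $\Sigma(w)$ be the smallest stable set containing $\{k:w_k\neq0\}$. A stable set that contains $k<l$ contains all $l+jk$, $j\geq0$. So a stable set is either infinite or has at most one element. In the latter case \eqref{e:nf} is a Bernoulli equation. We write
\[
\Sigma_m=\Sigma\cap[1,m],\qquad V^\Sigma=\{w:w_k=0\text{ for }k\notin\Sigma\}.
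\]
The holonomy stays constant when $p$ moves and $w$ follows the Schlesinger system of Section \ref{s:schlesinger}. The set $\Sigma(w)$ is constant along a solution.

\begin{thm}[Ax--Schanuel for isoholonomic deformations]\label{t:ax}
Let $(p(t),w(t))$ be a holomorphic solution of the Schlesinger system, parametrized by a connected complex manifold, and let $\Sigma=\Sigma(w)$. Suppose that $t\mapsto p(t)$ has generic rank $d\geq1$. Then for every $m$,
\[
\operatorname{trdeg}_\C\C\big(p_i(t),\,w_{i,k}(t):i<n,\ k\leq m\big)\ \geq\ d+(n-2)\,|\Sigma_m|.
\]
In particular, the functions $w_{i,k}$ on $\T$, for $i\leq n-2$ and $k\in\Sigma$, are algebraically independent over $\C(\M)$.
\end{thm}

For the deformation of \eqref{e:example}, $\Sigma$ contains every positive integer. So its coefficients satisfy no algebraic relation besides the linear ones defining $V$.

\subsection{Braid orbits and free holonomy groups}

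Let $B$ be a smooth connected algebraic variety with a non-constant morphism $B\to\M$. Analytic continuation of solutions gives an action of $\pi_1(B)$ on the sequences $w$. Under Proposition \ref{p:nf} it corresponds to the action of braids on holonomy representations. Its linear part is made of Gassner representations. These were used by Mar\'in \cite{Mar} to study topological moduli of germs, and their finite orbits were classified by Cousin and Moussard \cite{CM}.

\begin{thm}[Orbit closures]\label{t:orbits}
For every such $B$, every $w$ and every $m$, the $\pi_1(B)$-orbit of $(w_1,\dots,w_m)$ is Zariski dense in $V^{\Sigma(w)_m}$.
\end{thm}

Note that $B$ may be any curve in $\M$ and that $w$ is arbitrary.

Ilyashenko and Pyartli \cite{IP} proved freeness of the holonomy group at infinity for generic polynomial vector fields. Theorem \ref{t:orbits} shows that a single parameter is enough for this, provided that it moves the singular points.

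\begin{thm}[Free holonomy]\label{t:free}
Let $(\F_b,E_b)_{b\in B}$ be a holomorphic family of pairs whose configuration map $B\to\M$ is a non-constant algebraic morphism. Suppose that one member has generic indices and non-solvable holonomy. Then the holonomy representation of $\F_b$ is injective, except for $b$ in a set that is locally a countable union of proper analytic subsets.
\end{thm}

Section 2 treats normal forms and the Schlesinger system. Section 3, the core of the paper, proves Theorem \ref{t:orbits}. Section 4 deals with free holonomy groups, and Section 5 with transcendence and algebraizability.

\section{Normal forms along an invariant curve}

Let $U=\C\setminus\{p_1,\dots,p_{n-1}\}$. The group $\pi=\pi_1(U)$ is free on loops $\gamma_i$ around the $p_i$, $i<n$. The linear part of the holonomy is the character $\chi(\gamma_j)=\exp(2\pi\sqrt{-1}\,\alpha_j)$, whose image is free abelian of rank $n-1$. We denote the holonomy of \eqref{e:nf} by $\rho_w$.

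Put $e_k=y^{k+1}\partial_y$, so that $[e_k,e_l]=(l-k)e_{k+l}$. For a stable set $\Sigma$, the space $\prod_{k\in\Sigma}\C e_k$ is a Lie algebra. Let $D_\Sigma$ be the group generated by its exponentials and the linear maps. If $w\in V^\Sigma$, then $\rho_w$ takes values in $D_\Sigma$.

Finally, put $O=\{1,\dots,n-1\}$ and $\alpha_I=\sum_{i\in I}\alpha_i$ for $I\subset O$.

\subsection{Proof of Proposition \ref{p:nf}}

For $k\geq1$ and $v\in V$ set
\[
\nabla_kg=g'+kg\sum_{i<n}\frac{\alpha_i}{x-p_i},\qquad R_v=\sum_{i<n}\frac{\alpha_iv_i}{x-p_i}.
\]

\begin{lem}\label{l:derham}
Let $K\subset\C$ be a field containing the $\alpha_i$ and the $p_i$, $i<n$.
\begin{enumerate}
\item Every element of $K[U]$ is of the form $\nabla_kg+R_v$, with $g\in K[U]$ and $v\in V\cap K^{n-1}$.
\item If $g$ is holomorphic on $U$ and $\nabla_kg=R_v$, then $g=0$ and $v=0$.
\end{enumerate}
\end{lem}

\begin{proof}
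For $j\geq1$, the function $\nabla_k(x-p_i)^{-j}$ has leading term $(k\alpha_i-j)(x-p_i)^{-j-1}$ at $p_i$. For $j\geq0$, the function $\nabla_kx^j$ has leading term $(j+k\alpha_O)x^{j-1}$ at infinity. These coefficients are non-zero, and all other poles of these functions are simple. Subtracting a combination of them leaves a function with simple poles that vanishes to order two at infinity. Such a function is an $R_v$.

In item 2 the equation has regular singularities, so $g$ is rational. The same leading terms show that $g$ has no pole and vanishes at infinity.
\end{proof}

\begin{lem}\label{l:RH}
Let $\Sigma$ be stable. Every representation $\pi\to D_\Sigma$ with linear part $\chi$ is conjugate to $\rho_w$ for some $w\in V^\Sigma$. If $\rho_w$ and $\rho_{w'}$ are formally conjugate, then $w$ and $w'$ differ by a scaling.
\end{lem}

\begin{proof}
Suppose two representations with linear part $\chi$ agree modulo $y^{k+1}$. Modulo $y^{k+2}$ they differ by a cocycle of $\pi$ with values in the line $\C e_k$. Conjugation by $\exp(ce_k)$ changes this cocycle by the coboundary of $ce_k$, up to sign. Since $\chi^k\neq1$, we have $H^0(\pi,\C e_k)=0$ and $\dim H^1(\pi,\C e_k)=n-2$.

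Replace $w_k$ by $w_k+v$ in \eqref{e:nf}. Modulo $y^{k+2}$, this is the effect of the substitution $y\mapsto y+g(x)y^{k+1}$, where $g$ is a multivalued solution of $\nabla_kg=R_v$. The resulting cocycle is the monodromy of this affine equation. Its class vanishes exactly when there is a single valued solution. By Lemma \ref{l:derham}, the linear map $V\to H^1(\pi,\C e_k)$ so defined is injective, hence bijective.

Existence follows by induction on $k$. For $k\in\Sigma$ we cancel the cocycle by a choice of $w_k$ and a conjugation. For $k\notin\Sigma$ there is nothing to do, because two elements of $D_\Sigma$ that agree modulo $y^{k+1}$ agree modulo $y^{k+2}$.

For uniqueness, rescale so that the conjugacy $h$ is tangent to the identity. Suppose that $w_j=w'_j$ for $j<k$ and that $h\equiv y$ modulo $y^{k+1}$. The class of $w'_k-w_k$ is zero, so $w_k=w'_k$. Then $H^0=0$ gives $h\equiv y$ modulo $y^{k+2}$, and the induction continues.
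\end{proof}

Taking for $\Sigma$ all positive integers gives the first claim of Proposition \ref{p:nf}.

Suppose now that the pair is algebraic. The surface, the foliation, the curve with its coordinate and the singular points are defined over a finitely generated field $K$. Since $E\setminus\{p_n\}$ is affine, we can lift $x$ and a frame $y$ of the conormal bundle to its formal neighbourhood, whose ring is then $K[x][[y]]$. The foliation reads
\[
\dd y=\sum_{k\geq0}r_k(x)\,y^{k+1}\dd x,\qquad r_k\in K[U].
\]
The tangential eigenvalues are non-zero, so $r_0\,\dd x$ has simple poles, at $p_n$ as well. Hence $r_0=\sum_{i<n}\alpha_i/(x-p_i)$.

The substitution $y\mapsto y+gy^{k+1}$ adds $\nabla_kg$ to $r_k$ and leaves the earlier coefficients unchanged. By Lemma \ref{l:derham}, a sequence of such substitutions gives an equation \eqref{e:nf} with coefficients in $K$. Any other normal form is defined over $K(c)$, where $c$ is the scaling factor. \qed

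\subsection{The Schlesinger system}\label{s:schlesinger}

Put $X_i=\alpha_i(e_0+\sum_kw_{i,k}e_k)$, and identify a vector field with its coefficient. The equation $\dd y=\sum_iX_i\,\dd\log(x-p_i)$ is integrable in the variables $(x,y,p)$ when
\begin{equation}\label{e:schlesinger}
\dd X_i=\sum_{j\in O\setminus\{i\}}[X_i,X_j]\,\dd\log(p_i-p_j).
\end{equation}
This is Schlesinger's classical computation, which is valid in any Lie algebra. The system \eqref{e:schlesinger} is completely integrable and preserves $\sum X_i$. Along a solution, the holonomy of \eqref{e:nf} is constant up to conjugacy.

We regard elements of $\C^{n-1}$ as functions on $O$, with the pointwise product and the bilinear form $\langle u,v\rangle=\sum\alpha_iu_iv_i$. Thus $V$ is the orthogonal of the constants. Define a self-adjoint operator $L_{ij}$ by
\[
(L_{ij}v)_i=\alpha_j(v_i-v_j),\qquad(L_{ij}v)_j=\alpha_i(v_j-v_i),
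\]
the other entries being zero. For a linear combination $L$ of the $L_{ij}$, let $\xi_L$ be the vector field
\begin{equation}\label{e:xi}
\dot w_m=-m\,Lw_m+\sum_{k+l=m,\ k,l\geq1}(l-k)\,(Lw_k)\,w_l .
\end{equation}
Expanding the brackets, \eqref{e:schlesinger} becomes $\dd w=\Omega(w)$, where
\[
\Omega=\sum_{i<j<n}\xi_{L_{ij}}\,\dd\log(p_i-p_j).
\]
By \eqref{e:xi}, the space $V^\Sigma$ is invariant for every stable $\Sigma$.

Let $A_m$ be the group of polynomial automorphisms of $V^m=\{(w_1,\dots,w_m)\}$ that commute with scaling. It is a linear algebraic group, acting faithfully on the polynomials of weight at most $m$, where $w_k$ has weight $k$. Taking linear parts gives a homomorphism $A_m\to GL(V)^m$ with unipotent kernel. The field $\xi_L$ belongs to the Lie algebra of $A_m$, and its linear part is $(-kL)_{k\leq m}$.

The truncated system is therefore solved by $w=Y\cdot w(t_0)$, where $Y$ is an $A_m$-valued solution of the linear equation $\dd Y=\Omega Y$. In particular, all solutions are holomorphic on the whole of $\T$.

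\section{Monodromy of the Schlesinger system}

Let $G_m\subset A_m$ be the identity component of the Zariski closure of the monodromy group over $B$. Let $G'_m$ be its derived group. We prove the following stronger form of Theorem \ref{t:orbits}.

\begin{thm}\label{t:derived}
The $G'_m$-orbit of $(w_1,\dots,w_m)$ is open and dense in $V^{\Sigma(w)_m}$.
\end{thm}

Choose a smooth connected algebraic curve $C\to B$ through the base point, on which $p$ is not constant. Let $\overline C$ be its compactification. We first show that the residues of $\Omega$ on $\overline C$ lie in the Lie algebra of $G_m$. Their linear parts will then let us move each $w_k$ independently. Their quadratic parts will show that $w_{k+l}$ cannot be a function of the earlier coefficients.

\subsection{Residues and clusters}

Let $q\in\overline C\setminus C$. The residue of $\Omega$ at $q$ is $\xi_{L_q}$, where
\[
L_q=\sum_{i<j<n}\operatorname{ord}_q(p_i-p_j)\,L_{ij}.
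\]
Let $\nu_0$ be the least of these orders. For each integer $r>\nu_0$, the condition $\operatorname{ord}_q(p_i-p_j)\geq r$ is an equivalence relation on $O$. Its classes with at least two elements are the \emph{clusters} at $q$. They are proper subsets of $O$, and any two are nested or disjoint. Let $\nu_I\geq1$ be the number of $r$ for which $I$ is a class.

For $I\subset O$ let $\one_I$ be its indicator function, and put
\[
\bar v_I=\langle v,\one_I\rangle/\alpha_I,\qquad P_Iv=(v-\bar v_I)\one_I .
\]
The operator $P_I$ is an orthogonal projection of $V$. Its image consists of the elements supported in $I$, and its kernel of those that are constant on $I$. Since $\sum_{\{i,j\}\subset I}L_{ij}=\alpha_IP_I$, we have
\[
L_q=\nu_0\alpha_O\,\mathrm{Id}+\sum_I\nu_I\alpha_IP_I\quad\text{on }V,
\]
where the sum runs over the clusters at $q$.

These clusters, together with the root $O$, are the vertices of a tree ordered by inclusion. For a vertex $a$, let $V_a\subset V$ be the space of elements supported in $a$ and constant on each smaller cluster. Then $V=\bigoplus V_a$. The projection $P_I$ is the identity on $V_a$ if $a\subset I$, and is zero on $V_a$ otherwise. So $L_q$ acts on $V_a$ by
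\[
\psi_a=\nu_0\alpha_O+\sum_{I\supset a}\nu_I\alpha_I .
\]

\begin{lem}\label{l:residues}
Each $\xi_{L_q}$ belongs to the Lie algebra of $G_m$.
\end{lem}

\begin{proof}
Let $\Lambda=\bigoplus_{i<n}\Z\alpha_i$. By genericity $\Lambda\cap\Z=0$. The eigenvalues of $\xi_{L_q}$ on polynomials are those of its linear part, so they lie in $\Lambda$. The same then holds in every algebraic representation of $A_m$.

By Chevalley's theorem \cite[5.1]{Bo}, the Zariski closure of the monodromy group over $C$ is the stabilizer of a line $\ell$ in some representation $F$ of $A_m$. Parallel transport of $\ell$ gives a line subbundle of $C\times F$. The connection is logarithmic, so this extends to a subbundle $\mathcal L$ of $\overline C\times F$, invariant under the connection.

Up to sign, $\deg\mathcal L$ is the sum of the residues of the induced connection. These are eigenvalues of the $\xi_{L_q}$. Thus $\deg\mathcal L\in\Lambda\cap\Z=0$, and the map $\overline C\to\mathbb P(F)$ defined by $\mathcal L$ is constant. Hence $\Omega|_C$ preserves $\ell$, and so do its residues.
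\end{proof}

The $\psi_a$ may satisfy linear relations, since a cluster can be the union of smaller ones. The next lemma excludes the short relations.

\begin{lem}\label{l:resonance}
Let $\mu$ be an integer valued function on the vertices, with sum zero. Suppose that it is positive at no more than two vertices and negative at no more than two. If $\sum\mu(a)\psi_a=0$, then $\mu=0$.
\end{lem}

\begin{proof}
Put $\mu_I=\sum_{a\subset I}\mu(a)$ and $h(a)=\sum_{I\supset a}\nu_I\mu_I$, where $I$ runs over clusters. Thus $h(O)=0$. If $a_i$ is the smallest vertex containing $i$, then
\[
0=\sum_a\mu(a)\psi_a=\sum_{i<n}h(a_i)\,\alpha_i .
\]
So $h(a_i)=0$ for all $i$. A vertex where $h\neq0$ is therefore not the root, and is the union of its children. It has at least three neighbours.

For adjacent vertices $a$ and $b$, the difference $h(b)-h(a)$ is a positive multiple of the total $\mu$-mass on the side of the edge containing $b$. Suppose $h\neq0$. Changing signs if necessary, we have $\max h>0$. Take a connected component of the set where the maximum is attained. All its vertices have at least three neighbours, so at least three edges leave it. They lead to three disjoint branches of negative mass, contrary to the hypothesis. Thus $h=0$. Hence every $\mu_I$ vanishes, and $\mu=0$.
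\end{proof}

We will use two consequences of the lemma.
\begin{itemize}
\item[(R1)] For each cluster $I$ at $q$, the operator $\ad P_I$ on $\mathfrak{gl}(V)$ is a polynomial in $\ad L_q$. Indeed, $\psi_a-\psi_b=\psi_c-\psi_d$ forces either $(a,b)=(c,d)$, or $a=b$ and $c=d$.
\item[(R2)] If $a\neq b$ and $k,l\geq1$, then $(k+l)L_q-k\psi_a-l\psi_b$ is invertible on $V$.
\end{itemize}

\subsection{The linear part}

We now consider the clusters at all points $q$ together. Two clusters $I,J$ \emph{cross} if $I\cap J$, $I\setminus J$ and $J\setminus I$ are non-empty. The \emph{crossing graph} has the clusters as vertices and the crossing pairs as edges.

\begin{lem}\label{l:separate}
The crossing graph has a connected component $\mathcal K$, with at least one edge, such that any two elements of $\{1,\dots,n\}$ are separated by some $I\in\mathcal K$.
\end{lem}

\begin{proof}
Say that a four-element set $Q=\{a,b,c,d\}\subset\{1,\dots,n\}$ \emph{moves} if its cross-ratio is not constant on $C$. At least one set moves. Consider
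\[
\frac{(p_a-p_b)(p_c-p_d)}{(p_a-p_c)(p_b-p_d)},
\]
omitting the factors that contain $p_n$. Its order at $q$ is $\sum\nu_I\varepsilon_I$. Here $\varepsilon_I=1$ if $I$ induces on $Q$ the partition $ab|cd$, $\varepsilon_I=-1$ if it induces $ac|bd$, and $\varepsilon_I=0$ otherwise. If $Q$ moves, this function has a zero. By symmetry, each of the three partitions of $Q$ into pairs is induced by a cluster. Clusters that induce different partitions into pairs cross. So all clusters that split $Q$ into pairs lie in one component $\mathcal K(Q)$.

Suppose that $Q=\{a,b,c,d\}$ and $Q'=\{a,b,c,e\}$ both move. Take $I$ inducing $ad|bc$ and $J$ inducing $ae|bc$. If one of them splits both sets into pairs, then $\mathcal K(Q)=\mathcal K(Q')$. Otherwise they induce $ad|be$ and $ae|bd$ on $\{a,b,d,e\}$. Then they cross, and again $\mathcal K(Q)=\mathcal K(Q')$.

If $Q$ moves, $i\in Q$ and $j\notin Q$, then some moving subset of $Q\cup\{j\}$ contains $i$ and $j$. Otherwise, after sending $p_i$ to $\infty$ and $p_j$ to $0$, the other three points would have constant ratios, and $Q$ would not move.

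Fix a moving set $Q_0$ and two indices $i,j$. At most two such exchanges give a moving set $Q$ containing $i$ and $j$, with $\mathcal K(Q)=\mathcal K(Q_0)$. Some partition of $Q$ into pairs separates $i$ from $j$. So we can take $\mathcal K=\mathcal K(Q_0)$.
\end{proof}

For crossing $I,J$, let $\Pi_{IJ}\subset V$ be the plane of elements supported in $I\cup J$ and constant on each of $I\cap J$, $I\setminus J$ and $J\setminus I$. It has the orthogonal basis of non-isotropic vectors
\begin{equation}\label{e:basis}
f_{IJ}=\frac{\one_{I\cap J}}{\alpha_{I\cap J}}-\frac{\one_{I\setminus J}}{\alpha_{I\setminus J}}\in\operatorname{im}P_I,\qquad
g_{IJ}=\frac{\one_I}{\alpha_I}-\frac{\one_{J\setminus I}}{\alpha_{J\setminus I}}\in\ker P_I .
\end{equation}
Exchanging $I$ and $J$ gives a second basis. The vectors $f_{IJ}$ and $f_{JI}$ are neither proportional nor orthogonal. So $P_I$ and $P_J$ preserve $\Pi_{IJ}$ and have no common invariant line in it.

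The orthogonal of $\Pi_{IJ}$ consists of the $v\in V$ with the same average $c$ on the three sets. For such $v$,
\[
P_IP_Jv=(v-c)\one_{I\cap J}=P_JP_Iv .
\]
Therefore the derived algebra of the Lie algebra generated by $P_I$ and $P_J$ is $\mathfrak{sl}(\Pi_{IJ})$, acting by zero on $\Pi_{IJ}^\perp$.

\begin{lem}\label{l:irreducible}
The projections $P_I$, for $I$ a cluster, act irreducibly on $V$.
\end{lem}

\begin{proof}
Let $F$ be an invariant subspace. It is invariant under each $\mathfrak{sl}(\Pi_{IJ})$, so it either contains $\Pi_{IJ}$ or is orthogonal to it.

Suppose $J$ and $J'$ both cross $I$. Up to a non-zero factor, $\langle f_{IJ},f_{IJ'}\rangle$ equals
\[
\alpha_I\,\alpha_{I\cap J\cap J'}-\alpha_{I\cap J}\,\alpha_{I\cap J'} .
\]
This is a non-zero quadratic polynomial in the indices, because $\alpha_I$ does not divide the second term. By genericity $\Pi_{IJ}$ and $\Pi_{IJ'}$ are not orthogonal. Hence $F$ either contains all planes attached to edges of $\mathcal K$, or is orthogonal to all of them. Since $F^\perp$ is also invariant, it suffices to show that $F=0$ in the second case.

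In that case each $v\in F$ has the same average $c(v)$ on all $I\in\mathcal K$. Moreover $P_Iv=(v-c(v))\one_I$ lies in $F$, and $c(P_Iv)=0$. By iteration,
\[
(v-c(v))\,\one_{I_1}\cdots\one_{I_r}\in V\qquad\text{for all }r\geq1\text{ and }I_1,\dots,I_r\in\mathcal K .
\]
So $v-c(v)$ is orthogonal to all these products of indicator functions. By Lemma \ref{l:separate}, the sets in $\mathcal K$ cover $O$ and separate its points, so the products span $\C^{n-1}$. Thus $v$ is constant, and $v=0$.
\end{proof}

\begin{prop}\label{p:linear}
There is a connected semisimple subgroup $S\subset G'_m$ that fixes the coordinates $w_1,\dots,w_{m-1}$ and whose linear action on the last factor is transitive on $V\setminus\{0\}$.
\end{prop}

\begin{proof}
Let $\mathfrak s$ be the derived algebra of the Lie algebra generated by all the $P_I$. By Lemma \ref{l:irreducible}, $\mathfrak s$ is semisimple, acts irreducibly, and contains the traceless parts of the $P_I$.

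Since $\mathfrak s$ contains $\mathfrak{sl}(\Pi_{IJ})$, it contains an operator $z\mapsto\lambda(z)u$ of rank one. Let $v\neq0$. Then $\mathfrak sv$ contains $\lambda(g^{-1}v)\,gu$ for every $g$ in the connected group with Lie algebra $\mathfrak s$. By irreducibility, $\lambda(g^{-1}v)\neq0$ for a dense set of $g$, and the corresponding vectors $gu$ span $V$. So $\mathfrak sv=V$, and this group is transitive on $V\setminus\{0\}$. It follows that $\mathfrak s$ is simple. Otherwise $V$ would be a non-trivial tensor product, and the decomposable tensors would form a proper invariant cone.

The traceless parts $L_q^0$ of the $L_q$ generate a non-zero subalgebra of $\mathfrak s$. By (R1) it is an ideal, so it equals $\mathfrak s$. The elements $(kL_q^0)_{k\leq m}$ therefore generate a subalgebra of $\mathfrak s^m$ that maps onto each factor. If it were proper, Goursat's lemma would give $k\neq l$ and an automorphism of $\mathfrak s$ sending $kL_q^0$ to $lL_q^0$ for all $q$. This is impossible, because some $\ad L_q$ has a non-zero eigenvalue and automorphisms preserve its spectral radius.

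By Lemma \ref{l:residues}, after taking derived algebras, the image of $\operatorname{Lie}G_m$ in $\mathfrak{gl}(V)^m$ contains $\mathfrak s^m$. Take a Levi subalgebra of the preimage of $0\times\dots\times0\times\mathfrak s$, and let $S$ be the corresponding connected group. It is perfect, so it lies in $G'_m$. Its image in $A_{m-1}$ is perfect and unipotent, hence trivial.
\end{proof}

\subsection{The quadratic part}

The next lemma says that no change of variables removes the quadratic terms of \eqref{e:xi} for all residues at once.

\begin{lem}\label{l:quadratic}
Let $k\neq l$ be positive integers. There is no bilinear map $\beta:V\times V\to V$ that satisfies, for every $L=L_q$,
\begin{equation}\label{e:split}
(k+l)L\beta(u,v)-k\beta(Lu,v)-l\beta(u,Lv)=(l-k)\big((Lu)v-u(Lv)\big).
\end{equation}
\end{lem}

\begin{proof}
Suppose $\beta$ exists, and let $I$ be a cluster at $q$. Take $f\in V_a$ and $g\in V_b$, where $a\subset I$ and $b\not\subset I$. Since $f$ is supported in $I$ and $g$ is constant on $I$, the product $fg$ is a multiple of $f$. Equation \eqref{e:split} gives
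\[
\big((k+l)L_q-k\psi_a-l\psi_b\big)\beta(f,g)=(l-k)(\psi_a-\psi_b)\,fg .
\]
The operator on the left is invertible by (R2), and it multiplies $f$ by $l(\psi_a-\psi_b)$. Hence $\beta(f,g)=\frac{l-k}{l}fg$. In the same way $\beta(g,f)=-\frac{l-k}{k}fg$. By bilinearity,
\[
\beta(f,g)-\beta(g,f)=\frac{l^2-k^2}{kl}\,fg\qquad\text{for all }f\in\operatorname{im}P_I,\ g\in\ker P_I .
\]

Now take crossing clusters $I,J$, and restrict the alternating part of $\beta$ to the plane $\Pi_{IJ}$. In the basis \eqref{e:basis} we have $f_{IJ}g_{IJ}=f_{IJ}/\alpha_I$, so the image of this restriction is the line $\C f_{IJ}$. By symmetry it is also $\C f_{JI}$. These lines are distinct, a contradiction.
\end{proof}

\subsection{Proof of Theorems \ref{t:derived} and \ref{t:orbits}}

Put $\Sigma=\Sigma(w)$. The group $G_m$ preserves $V^{\Sigma_m}$ and maps onto $G_{m-1}$. Let $Z\subset V^{\Sigma_m}$ be the closure of the $G'_m$-orbit of $(w_1,\dots,w_m)$. It is irreducible, and the orbit is open in it. We prove $Z=V^{\Sigma_m}$ by induction on $m$, starting from the trivial case $m=0$.

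By induction $Z$ dominates $V^{\Sigma_{m-1}}$. If $m\notin\Sigma$ we are done. So assume $m\in\Sigma$.

The group $S$ of Proposition \ref{p:linear} permutes the graphs of the polynomial maps $V^{m-1}\to V$ that are homogeneous of weight $m$. This is an affine action of a semisimple group, so it has a fixed point $\sigma$. In each fibre of $V^m\to V^{m-1}$, the group $S$ fixes the point of the graph of $\sigma$ and is transitive on the complement. Consequently either $Z=V^{\Sigma_m}$, or $Z$ is the graph of $\sigma$ over $V^{\Sigma_{m-1}}$. We exclude the second case.

Suppose first that $m$ is not a sum of two distinct elements of $\Sigma$. By \eqref{e:xi}, the zero section of $V^{\Sigma_m}\to V^{\Sigma_{m-1}}$ is invariant under $G_m$. So $S$ fixes it pointwise, and it equals $Z$. But $w_m\neq0$ by the minimality of $\Sigma(w)$, a contradiction.

Suppose next that $m=k+l$ with $k\neq l$ in $\Sigma$. Let $N$ be the subgroup of $G'_m$ acting trivially on $V^{\Sigma_{m-1}}$. It is normal in $G_m$, contains $S$, and fixes the graph $Z$ pointwise. Thus $Z$ is exactly the fixed set of $N$ in $V^{\Sigma_m}$, and is invariant under $G_m$. By Lemma \ref{l:residues}, every $\xi_{L_q}$ is tangent to $Z$. For $L=L_q$ this is the polynomial identity
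\[
\dd\sigma(\xi_L)=-m\,L\sigma+\sum_{i+j=m}(j-i)(Lz_i)z_j,\qquad z\in V^{\Sigma_{m-1}} .
\]
The map $\sigma$ has no linear term, since its variables have weight less than $m$. Let $\beta(z_k,z_l)$ be its part that is bilinear in $z_k$ and $z_l$. The corresponding part of the identity is \eqref{e:split}. This contradicts Lemma \ref{l:quadratic} and proves Theorem \ref{t:derived}.

The Zariski closure of the $\pi_1(B)$-orbit lies in $V^{\Sigma_m}$ and contains the $G'_m$-orbit. So Theorem \ref{t:orbits} follows. \qed

\section{Free holonomy groups}

The next lemma is a formal version, inside $D_\Sigma$, of the known principle that generic conjugates of germs satisfy no relation (see \cite{MRR}).

\begin{lem}\label{l:faithful}
If $\Sigma$ is stable and infinite, then $\rho_w$ is injective for some $w\in V^\Sigma$.
\end{lem}

\begin{proof}
Let $R$ be the intersection of the kernels of all $\rho_w$, $w\in V^\Sigma$. The Taylor coefficients of $\rho_w(\gamma)$ are polynomials in $w$. By Baire's theorem in the Fr\'echet space $V^\Sigma$, some $\rho=\rho_w$ has kernel exactly $R$. Put $\Gamma=\rho(\pi)$ and $f_i=\rho(\gamma_i)$.

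Fix $i$ and $s\in\Sigma$. Conjugate $f_i$ by $\exp(\varepsilon e_s)$ and keep the other generators fixed. By Lemma \ref{l:RH}, the new representation still kills $R$. Differentiating at $\varepsilon=0$ shows that, for $\gamma\in R$, the element
\[
\rho\Big(\frac{\partial\gamma}{\partial\gamma_i}\Big)(1-f_i)=\sum_fn_f\,f\in\Z[\Gamma]
\]
annihilates $e_s$. Here $\partial/\partial\gamma_i$ is the Fox derivative, and $\Gamma$ acts by push-forward.

Take $k<l$ in $\Sigma$ and $s=l+jk$. As $e_s=y^{jk}e_l$, we obtain
\[
\sum_fn_f\,\big(f^{-1}(y)\big)^{jk}\,f_*e_l=0\qquad\text{for all }j\geq0 .
\]
The series $(f^{-1}(y))^k$, $f\in\Gamma$, are pairwise distinct, because the image of $\chi$ has no torsion. By Vandermonde's determinant over $\C((y))$, all $n_f$ vanish.

Since $f_i$ has infinite order, $1-f_i$ is not a zero divisor in $\Z[\Gamma]$. So all Fox derivatives of $\gamma$ vanish in $\Z[\pi/R]$. This means that $\gamma\in[R,R]$ (see \cite{Fox}). Thus $R$ is a perfect subgroup of a free group, and is trivial.
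\end{proof}

\begin{cor}\label{c:solvable}
The group $\rho_w(\pi)$ is solvable if and only if $\Sigma(w)$ has at most one element.
\end{cor}

\begin{proof}
If $\Sigma=\Sigma(w)$ has at most one element, then $D_\Sigma$ is solvable. Conversely, suppose that $\rho_w$ kills a term of the derived series of $\pi$. This term is a characteristic subgroup, so it is killed along the whole $\pi_1(\M)$-orbit of $w$. By Theorem \ref{t:orbits} it is killed by every $\rho_{w'}$, $w'\in V^\Sigma$. By Lemma \ref{l:faithful}, $\Sigma$ is not infinite.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:free}]
Let $b_0$ be the given member and $w$ its normal form. Then $\Sigma=\Sigma(w)$ is infinite. Transport a loop $\gamma\in\pi$ over the universal cover $\widetilde B$. The set of parameters where its holonomy is trivial is an analytic subset of $\widetilde B$.

Suppose this set is all of $\widetilde B$. At the points above $b_0$, we find that $\rho_w$ kills the image of $\gamma$ under every braid coming from $\pi_1(B)$. Equivalently, $\rho_{w'}(\gamma)=\mathrm{id}$ for all $w'$ in the $\pi_1(B)$-orbit of $w$. By Theorem \ref{t:orbits} this holds for all $w'\in V^\Sigma$, so $\gamma=1$ by Lemma \ref{l:faithful}. Hence each of the countably many $\gamma\neq1$ defines a proper analytic subset.
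\end{proof}

\section{Transcendence and algebraizability}

\subsection{Proof of Theorem \ref{t:ax}}

We follow the differential approach to Ax--Schanuel theorems of Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN}. Their main theorem assumes that the Galois group is sparse, which we do not know here. So we give the argument in the form we need.

Fix $m$ and regard $A_m$ as a matrix group. Let $B$ be the smooth locus of the Zariski closure of the image of $t\mapsto p(t)$. We work near a general parameter $t_0$. Let $Y$ be the solution of $\dd Y=\Omega Y$ on $B$ with $Y(p(t_0))=1$. Changing $t_0$ only multiplies $Y$ by a constant on the right. Let $W\subset B\times A_m$ be the Zariski closure of the set
\[
W_{\rm an}=\{(p(t),Y(p(t)))\}.
\]
It is irreducible and dominates $B$. Put
\[
\Phi(b,g)=Y(b)^{-1}g,\qquad\theta=\Phi^{-1}\dd\Phi=g^{-1}\dd g-g^{-1}\Omega g .
\]
The map $\Phi$ is multivalued, but the form $\theta$ is algebraic. Let $W^\circ$ be the Zariski open set of smooth points of $W$ where $\theta|_W$ has maximal rank. Since $t_0$ is general, $(p(t_0),1)\in W^\circ$.

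By the constant rank theorem, the space $\theta(T_zW)$ depends locally only on $\Phi(z)$. As $\Phi=1$ on $W_{\rm an}$, this space is constant on a Zariski dense subset of $W^\circ$. It depends algebraically on $z$, so it is a fixed space $\mathfrak h$ on all of $W^\circ$. The equation $\dd\theta=-\theta\wedge\theta$ shows that $\mathfrak h$ is a Lie algebra.

Let $H$ be the connected Lie subgroup with Lie algebra $\mathfrak h$. The continuation of $\Phi$ along any path in $W^\circ$ stays in $H$. So $H$ contains the monodromy of $Y$ along loops coming from $W^\circ$. These loops form a subgroup of finite index in $\pi_1(B)$, because $W^\circ\to B$ is dominant. Hence the Zariski closure of $H$ contains $G_m$. A linear Lie algebra and its algebraic hull have the same derived algebra \cite[7.9]{Bo}. Therefore
\[
\mathfrak h\supset\operatorname{Lie}G'_m .
\]

Let $W'\subset B\times V^{\Sigma_m}$ be the Zariski closure of the truncated solution $(p(t),w(t))$. Its dimension is the transcendence degree in the statement. We may assume that $(p(t_0),w(t_0))$ is a smooth point of $W'$ and that $p$ has rank $d$ at $t_0$. Near this point consider
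\[
\Psi:W'\to V^{\Sigma_m},\qquad\Psi(b,z)=Y(b)^{-1}\cdot z .
\]
The map $(b,g)\mapsto(b,g\cdot w(t_0))$ sends $W$ to $W'$, and its composition with $\Psi$ is $\Phi\cdot w(t_0)$. So the image of $\dd\Psi$ contains $\mathfrak h\cdot w(t_0)$. By Theorem \ref{t:derived}, this is all of $V^{\Sigma_m}$. On the other hand $\Psi$ is constant along the solution, so $\ker\dd\Psi$ has dimension at least $d$. Thus
\[
\dim W'\geq d+(n-2)|\Sigma_m| .
\]
The last assertion of the theorem is the case $d=n-3$. \qed

\subsection{Proof of Theorem \ref{t:rigid}}

Let $(p(t),w(t))$, $t\in\T$, be the solution of the Schlesinger system through the normal form of $(\F,E)$. Put $\Sigma=\Sigma(w)$.

Suppose that the holonomy is not solvable, so that $\Sigma$ is infinite. An isoholonomic pair, together with its homeomorphism $E\to E'$, defines a point $t_0\in\T$. Its normal form is $(p(t_0),w(t_0))$. If the pair is algebraic, Proposition \ref{p:nf} shows that
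\[
\tau=\operatorname{trdeg}_\Q\Q\big(p_i(t_0),w_{i,k}(t_0)\big)<\infty .
\]
We show that only countably many $t_0$ have this property.

Let $\mathcal R$ be the countable ring of holomorphic functions on $\T$ generated over $\Q$ by the $p_i$ and the $w_{i,k}$, $i<n$. Let $\mathfrak p\subset\mathcal R$ be the ideal of functions vanishing at $t_0$. The local ring $\mathcal O_{\T,t_0}$ is Noetherian, so finitely many $f_1,\dots,f_r\in\mathfrak p$ generate $\mathfrak p\,\mathcal O_{\T,t_0}$.

Suppose that $t_0$ is not an isolated common zero of $f_1,\dots,f_r$. Then all of $\mathfrak p$ vanishes on some non-constant holomorphic disc through $t_0$. Any $\tau+1$ of the generators of $\mathcal R$ satisfy a non-trivial relation over $\Q$ at $t_0$, and this relation holds along the disc. So the transcendence degree along the disc is at most $\tau$. For large $m$ this contradicts Theorem \ref{t:ax}.

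Thus $t_0$ is an isolated common zero of a finite subset of $\mathcal R$. There are countably many such subsets, and each has at most countably many isolated zeros. This proves item 1.

Suppose now that the holonomy is solvable and that $e=E\cdot E\leq0$. By Corollary \ref{c:solvable}, the equation \eqref{e:nf} with data $(p(t),w(t))$ is polynomial in $y$ for every $t$. It defines a foliation on the ruled surface that compactifies $\mathcal O(e)$. In the chart $(1/x,\,x^{-e}y)$ the function $y$ is holomorphic. So the singularity at $p_n$ has non-zero tangential eigenvalue and index $e-\alpha_O=\alpha_n$. We obtain an algebraic pair isoholonomic to $(\F,E)$ with any given configuration. \qed

\subsection{Proof of Corollaries \ref{c:germs} and \ref{c:three}}

\begin{proof}[Proof of Corollary \ref{c:germs}]
We recall the standard construction of $\F_t$. Blow up the origin, and let $x$ denote the radial fibration onto $E$. Represent $t$ by an orientation preserving diffeomorphism $\phi:E\to\mathbb P^1$ that is holomorphic on small discs around the $p_i$.

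Over these discs keep the given complex structure. Over the complement of smaller discs, the foliation is transverse to the fibration near $E$. There we take as charts the maps $(\phi\circ x,F)$, where $F$ is a local submersive first integral. All these charts are holomorphically compatible. They define a new complex structure near $E$, for which the foliation is holomorphic and has the same transverse structure and the same singular germs. The curve $E$ is rational with self-intersection $-1$. Contracting it gives $\F_t$.

The blow-up of an algebraizable germ is isomorphic, near $E$, to an algebraic pair. The fibres of $\T\to\M$ are countable, so item 1 follows from Theorem \ref{t:rigid}.

The members of an equisingular unfolding are isoholonomic \cite{M}. By Theorem \ref{t:rigid}, the algebraizable ones lie in countably many fibres of the configuration map. This map is holomorphic and non-constant, which gives item 2.
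\end{proof}

\begin{proof}[Proof of Corollary \ref{c:three}]
The germs $\F_t$ realize every cross-ratio, so they give a continuum of classes.

The singularities after blow-up are hyperbolic. So each germ under consideration has four smooth, pairwise transverse separatrices, which can be straightened to lines. A formal conjugacy between the holonomies converges, since it conjugates hyperbolic germs. For germs with straight separatrices and given hyperbolic indices, the lines and the projective holonomy determine the analytic class; see \cite{M2} and the introduction of \cite{CG}. Hence every germ isoholonomic to $\F$ is analytically equivalent to some $\F_t$, and Corollary \ref{c:germs} applies.
\end{proof}

\end{document}
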